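# Secure Riemannian manifolds are flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Riemannian manifold is *secure* if the geodesics between any two of its points can be blocked by finitely many other points. Burns–Gutkin and Lafont–Schmidt conjectured that every secure closed manifold is flat. We prove this for all smooth metrics in all dimensions, and more generally for complete manifolds of finite volume.

## 1. Introduction

Throughout, $M$ is a connected, complete, $C^\infty$ Riemannian manifold of dimension $n\ge2$. A *segment* is a nonconstant geodesic segment. A pair $(x,y)\in M\times M$, with $x=y$ allowed, is *secure* if some finite subset of $M\setminus\{x,y\}$ meets every segment from $x$ to $y$. The manifold is *secure*, or has *finite blocking*, if all pairs are secure.

Closed flat manifolds are secure. They are even *uniformly secure*, meaning that a bounded number of blocking points suffices [GS]. Burns and Gutkin [BuG, Conjecture 5.5] and Lafont and Schmidt [LS] conjectured that no other closed manifold is secure.

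### Previous results

The conjecture was known in the following cases:

- locally symmetric spaces (Gutkin–Schroeder [GS]);
- metrics of nonpositive curvature, and metrics without conjugate points that have positive topological entropy [BuG, LS];
- uniformly secure metrics without conjugate points [BuG];
- metrics whose blocking sets satisfy additional continuity and separation conditions [LS];
- surfaces of positive genus (Bangert–Gutkin [BaG]), and uniformly secure surfaces that are not simply connected (Ho [H]).

Gerber and Ku [GK] proved that generic metrics are insecure. To my knowledge, the conjecture was open even for $S^2$ and for tori of dimension at least three. The case of tori is stated as a separate conjecture in [BaG].

### New results

**Theorem A.** *A secure complete Riemannian manifold of finite volume is flat. In particular, a closed Riemannian manifold is secure if and only if it is flat.*

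We prove a more precise statement.

**Theorem B.** *Let $M$ be complete, of finite volume, and not flat. Then at least one of the following holds.*

1. *Some pair of points is joined by infinitely many segments of bounded length.*
2. *In some nonempty open subset of $M\times M$, the secure pairs form a meagre set.*

Both alternatives are needed. By [GS], round spheres satisfy only the first, and closed hyperbolic manifolds satisfy only the second. The volume hypothesis cannot be dropped, since hyperbolic space is secure.

### The method

The starting point is the scheme of Albers and Frauenfelder [AF] for leaf-wise intersections. They obtain infinitely many solutions of a boundary value problem, and observe that these are geometrically distinct unless they lie on closed leaves. They control that incidence by evaluating at an intermediate time on a universal moduli space and choosing the parameter generically.

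We use this scheme for geodesic chords. The metric cannot be perturbed, so the parameter is the pair of endpoints. An incidence that survives a generic choice of endpoints holds identically and can be differentiated. In place of Floer homology, Poincaré recurrence supplies the infinitely many chords.

The accumulation of chords defines a space $N$ of Jacobi fields along each geodesic (§3). Differentiating the incidences at two blocking points shows that these fields are parallel (§§4–7). If $\dim N=n-1$, the curvature vanishes. Otherwise we obtain a continuum of closed geodesics through one point (§8). The use of parallel Jacobi fields on an open dense set is reminiscent of the rank theory of [BBE], but no result from [AF] or [BBE] is needed.

## 2. Smooth blocking points

Consider two conditions.

**(F)** For all $x,y,T$, only finitely many segments from $x$ to $y$ have length at most $T$.

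**(G)** The secure pairs are non-meagre in every nonempty open subset of $M\times M$.

Theorem B says that (F), (G) and finite volume imply flatness. Theorem A follows from it and the next lemma, which is essentially [LS, Proposition 2.1]. The halving argument is from [BuG, LS].

**Lemma 1.** *A secure manifold satisfies* (F).

*Proof.* Suppose infinitely many segments of length at most $T$ join $x$ to $y$. Infinitely many of them pass through one blocking point. Cut each of these there and keep a piece of length at most $T/2$. Only finitely many of the original segments share a given initial or final unit vector. Hence some pair is joined by infinitely many segments of length at most $T/2$.

Iterate. All the pieces lie in the compact ball of radius $T$ about $x$, on which the injectivity radius is bounded below. This is a contradiction. ∎

**From now on we assume (F) and (G).** By (F), the fibres of each $\exp_x$ are discrete. A segment is *nondegenerate* if its endpoints are not conjugate along it.

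**Lemma 2.** *Every nonempty open subset of $M\times M$ contains a nonempty open set $\mathcal U$ with the following property. There are finitely many smooth maps $z_j:\mathcal U\to M$, with $z_j(x,y)\notin\{x,y\}$, such that every nondegenerate segment with endpoints $(x,y)\in\mathcal U$ passes through some $z_j(x,y)$.*

*Proof.* Parametrize segments by $[0,1]$. The endpoint map is a local diffeomorphism on the manifold of nondegenerate segments. Cover this manifold by countably many local inverses $(x,y)\mapsto\gamma^{x,y}$, called branches. We define a countable set $\mathcal Z$ of smooth maps from open subsets of $M\times M$ to $M$. It consists of maps of two types.

The first type is $\gamma^{x,y}(t)$, for a branch $\gamma$ and a rational $t$.

For the second type, take two branches, possibly equal. Consider the $(x,y,t_1,t_2)$ at which $\operatorname{dist}(\gamma_1^{x,y}(t_1),\gamma_2^{x,y}(t_2))^2$ is smooth and has a nondegenerate critical point in $(t_1,t_2)$. They form a manifold that projects to $M\times M$ by a local diffeomorphism. Cover it by countably many local inverses and take the resulting maps $\gamma_1^{x,y}(t_1(x,y))$. Every crossing of nondegenerate segments from $x$ to $y$ with linearly independent velocities is the value of such a map.

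Restrict each $z\in\mathcal Z$ to the open set where $z(x,y)\notin\{x,y\}$.

Let $(x,y)$ be secure, and let $b$ be a blocking point lying on a nondegenerate segment. If two passages of nondegenerate segments through $b$ have independent velocities, then $b$ is a value of the second type. Otherwise, all these segments contain a common geodesic arc around $b$, and we may replace $b$ by a nearby value of the first type. Thus finitely many members of $\mathcal Z$ block all nondegenerate segments from $x$ to $y$.

Now fix a closed ball in the given open set, and a finite subset of $\mathcal Z$ defined on that ball. The pairs in the ball at which this subset blocks all nondegenerate segments form a closed set, because an unblocked nondegenerate segment persists when its endpoints move. Countably many such closed sets cover the secure pairs of the given open set. By (G), one of them has nonempty interior. ∎

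## 3. The orbit relation and its Jacobi fields

### Tangent spaces of subsets

We use the smooth Zariski tangent space. For a subset $S$ of a manifold and $p\in S$, put
$$T_pS=\bigcap\{\ker df_p:\ f\text{ is smooth and vanishes on }S\text{ near }p\}.$$
The following facts are elementary.

- **(T1)** Near $p$, the set $S$ lies in a submanifold $\Sigma$ with $T_p\Sigma=T_pS$. To construct it, take a maximal collection of functions $f$ with independent differentials at $p$. For nearby $q\in S$ we have $T_qS\subset T_q\Sigma$. Hence $\dim T_qS$ is upper semicontinuous, and $T_qS=T_q\Sigma$ if this dimension is constant near $p$.
- **(T2)** A smooth map taking $S$ into $S'$ takes tangent spaces into tangent spaces. Smooth maps that agree on $S$ have differentials that agree on $T_pS$.
- **(T3)** If $S'\subset S$ is dense in $S$ near $p\in S'$, then $T_pS'=T_pS$.
- **(T4)** A vector field is tangent to $S$ exactly when it preserves the local smooth functions vanishing on $S$. Hence the bracket of two fields tangent to $S$ is tangent to $S$.

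### Notation

Let $\pi:SM\to M$ be the unit tangent bundle, $\phi_t$ the geodesic flow, and $X$ its generator. Write $\gamma_v(t)=\pi\phi_tv$.

Let $\mathcal J_v$ be the space of normal Jacobi fields along $\gamma_v$. They satisfy $J''+RJ=0$, where $R=R(\cdot,\gamma_v')\gamma_v'$. The space $\mathcal J_v$ carries the symplectic form
$$\omega(J,K)=\langle J,K'\rangle-\langle J',K\rangle,$$
and each $L_t=\{J:J(t)=0\}$ is Lagrangian. Times $s,t$ are *nonconjugate* if $L_s\cap L_t=0$. In particular, such times are distinct.

As usual, $T_{\phi_tv}SM=\mathbb RX\oplus\mathcal J_v$, where $J$ has horizontal part $J(t)$ and vertical part $J'(t)$. Under this identification the differential of the flow is the identity.

### The space $N$

Let
$$\mathcal O=\{(v,\phi_\ell v):v\in SM,\ \ell\in\mathbb R\}\subset SM\times SM,$$
and define
$$N_v=\{\nu\in\mathcal J_v:(0,\nu)\in T_{(v,v)}\mathcal O\}.$$
The set $\mathcal O$ contains the diagonal and is invariant under all the maps $\phi_s\times\phi_r$. Consequently $N$ is flow-invariant, and
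$$T_{(v,\phi_\ell v)}\mathcal O=\mathbb R(X,0)\oplus\mathbb R(0,X)\oplus\{(J,K)\in\mathcal J_v^2:K-J\in N_v\}.\tag{1}$$

By upper semicontinuity, $\dim N_v$ is locally constant on an open dense set. Fix $d$ such that the interior $\Omega$ of $\{\dim N_v=d\}$ is nonempty. This set is flow-invariant. Put $\mathcal O_\Omega=\mathcal O\cap(\Omega\times\Omega)$.

By (T1), $\mathcal O_\Omega$ lies locally in a submanifold $\Sigma$ with $T\Sigma=T\mathcal O$ along $\mathcal O_\Omega$. In particular, $N$ is a smooth bundle over $\Omega$.

Sections 4–7 prove the following statement.

**Proposition 3.** *For $v\in\Omega$, every field in $N_v$ is parallel.*

In those sections we assume $d\ge1$, since otherwise there is nothing to prove.

Call $v\in\Omega$ *nonvertical* if $N_v\cap L_0=0$. This is an open condition. Call $(v,\ell)\in\Omega\times\mathbb R$ *nondegenerate* if $0,\ell$ are nonconjugate. These points are open and dense. We write
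$$w=\phi_\ell v,\qquad e(v,\ell)=(v,w),\qquad \operatorname{ev}(v,\ell)=(x,y)=(\pi v,\pi w).$$

Let $\mathcal H(v,w)$ be the kernel of $d(\pi\times\pi)$ on $T_{(v,w)}\mathcal O$. By (1),
$$\mathcal H(v,w)=\{(J,K)\in L_0\times L_\ell:K-J\in N_v\}.$$
We also write its elements as pairs of vertical vectors $(\delta v,\delta w)=(J'(0),K'(\ell))$.

If $(v,\ell)$ is nondegenerate, then $(J,K)\mapsto K-J$ is an isomorphism $\mathcal H\to N_v$. Moreover, $\pi\times\pi$ is then a submersion on $\Sigma$ at $(v,w)$. This gives the following fact.

**(S)** *Near such a pair $(v,w)$, $\mathcal H$ is the restriction to $\mathcal O$ of a smooth rank $d$ bundle on $\Sigma$.*

Here "near" refers to the topology of $SM\times SM$. Nearby pairs may be joined by arbitrarily long orbits. Fact (S) will let us transfer identities from long segments to short ones.

## 4. Good pairs

A *family* is a nonempty open set $\mathcal N$ of nondegenerate points of $\Omega\times\mathbb R$ such that $e(\mathcal N)$ is a dense subset of a relatively open subset of $\mathcal O_\Omega$. By (T3), $e(\mathcal N)$ has the same tangent spaces as $\mathcal O$. To *refine* a family is to pass to a subfamily. We do so in two ways.

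- If an open set $\mathcal U$ meets $\operatorname{ev}(\mathcal N)$, then $\mathcal N\cap\operatorname{ev}^{-1}\mathcal U$ is a family.
- If finitely many open subsets have dense union in $\mathcal N$, then one of them contains a family. Indeed, the image under $e$ of one of them is somewhere dense in $\mathcal O_\Omega$.

A *mark* on $\mathcal N$ is a smooth function $t$ on $\mathcal N$ together with a smooth map $p:\operatorname{ev}(\mathcal N)\to M$ such that $\gamma_v(t)=p(x,y)$. Differentiating this equation gives
$$dp(v,0),\ dp(0,w)\in\mathbb R\gamma_v'(t),\qquad dp(J(0),J(\ell))\equiv J(t)\pmod{\gamma_v'(t)}\tag{2}$$
for all $J\in\mathcal J_v$. Two marks $(t,p)$ and $(\tilde t,\tilde p)$ are *independent* if $(p,\tilde p)$ is a local diffeomorphism into $M\times M$. The endpoint marks $(0,x)$ and $(\ell,y)$ are independent.

**Lemma 4.**

1. *Independent marks have nonconjugate times.*
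2. *Two marks with everywhere distinct times become independent after refinement.*
3. *Given two independent marks, after refinement there is a mark whose time lies strictly between theirs.*

*Proof.* (1) Suppose $0\ne J\in L_t\cap L_{\tilde t}$. The vectors $(v,0)$, $(0,w)$ and $(J(0),J(\ell))$ are linearly independent. By (2), $d(p,\tilde p)$ maps them into a plane. This contradicts independence.

(2) Refine so that $(p,\tilde p)$ has constant rank. Along a curve in one of its fibres, the subsegment from $p$ to $\tilde p$ varies continuously with fixed endpoints. By (F) it is constant, so $x$ and $y$ only slide along a fixed geodesic. Thus
$$\ker d(p,\tilde p)\subset\mathbb R(v,0)+\mathbb R(0,w)\quad\text{for every }(v,\ell)\in\mathcal N.$$

Suppose the kernel is nonzero, and take a nonvanishing local section of it. By symmetry, assume that its first component is nonzero. Normalizing this component expresses $v$, locally on $e(\mathcal N)$, as a smooth function of $(x,y)$. By (T2) and (T3), $\delta v=0$ on $\mathcal H$ there. This says that $N_v\subset L_r$ for all $r$ near $\ell$, which is impossible since $d\ge1$.

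(3) Apply Lemma 2 inside the open image of $(p,\tilde p)$, and refine to the preimage of $\mathcal U$. By part 1, the subsegment between the marks is nondegenerate. It therefore passes through some $z_j(p,\tilde p)$ at an interior time.

Locally in $\mathcal N$, divide the subsegment into finitely many short closed arcs, each embedded and depending smoothly on $(v,\ell)$. The condition that a given $z_j(p,\tilde p)$ lies on a given arc is closed. Hence every nonempty open subset of $\mathcal N$ contains a nonempty open set on which one such condition holds. On that set the passage time is smooth. Take a maximal disjoint collection of such sets, group them by $j$, and refine. ∎

Start with the nondegenerate points over any nonempty relatively open subset of $\mathcal O_\Omega$. By Lemma 4, we can refine this family to obtain four pairwise independent marks
$$(0,x),\qquad(\ell,y),\qquad(\tau,z),\qquad(\tilde\tau,\tilde z).$$

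For $(v,\ell)\in\mathcal N$ and $(s,r)$ near $(0,\ell)$, let $\tau(s,r)$ be the time on $\gamma_v$ of the mark $z$ for the segment from $\gamma_v(s)$ to $\gamma_v(r)$. Put
$$C=\partial_xz,\quad A=\partial_yz,\quad c=\partial_s\tau,\quad a=\partial_r\tau,\quad u=\phi_\tau v.$$
By independence, $A$ and $C$ are invertible. Differentiation gives
$$Cv=cu,\qquad Aw=au,\qquad CJ(0)+AJ(\ell)\equiv J(\tau)\pmod u.\tag{3}$$
In particular, $a$ and $c$ are nonzero. Refine so that their signs are constant, and do the same for $\tilde z$.

We call the points of the resulting families, and their images under $e$, *good*. **Good pairs are dense in $\mathcal O_\Omega$.**

**Lemma 5.** *Let $(v,\ell)$ be good. Then $v$ and $w$ are nonvertical. Moreover, there is $\beta\in\operatorname{End}(N_v)$, independent of $(s,r)$ near $(0,\ell)$, such that*
$$J\in L_s,\quad \nu\in N_v,\quad J+\nu\in L_r\quad\Longrightarrow\quad J+\beta\nu\in L_{\tau(s,r)}.\tag{4}$$
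*The same holds for $\tilde\tau$, with an endomorphism $\tilde\beta$.*

*Proof.* On $e(\mathcal N)$ we have
$$w=\pm A^{-1}Cv/|A^{-1}Cv|,\tag{5}$$
with a fixed sign. Hence, on $\mathcal H$, $\delta v=0$ if and only if $\delta w=0$. A nonzero $\nu\in N_v\cap L_0$ would give an element $(\nu,0)\in\mathcal H$ violating this. So $v$ is nonvertical, and likewise $w$.

The map $Z(v,w)=\operatorname{sgn}(c)\,Cv/|Cv|$ is smooth on an open subset of $SM\times SM$, and it equals $u$ on $e(\mathcal N)$. Thus $(v,w)\mapsto(v,Z(v,w))$ maps $e(\mathcal N)$ into $\mathcal O$. By (T2), (T3) and (1), $dZ(0,\nu)\in\mathbb RX\oplus N_v$ for $\nu\in N_v$. Differentiating $Z(v,\phi_\ell v)=\phi_\tau v$ gives $dZ(J,J)\equiv J$ modulo $X$. So there is $\beta\in\operatorname{End}(N_v)$ with
$$dZ(J,J+\nu)\equiv J+\beta\nu\pmod X.\tag{6}$$

The vectors $dZ(X,0)$ and $dZ(0,X)$ are multiples of $X$ on $e(\mathcal N)$, and hence on $\mathcal O$ near $(v,w)$. Let $\varpi$ project a flow box around $u$ onto its space of flow lines. For $(s,r)$ near $(0,\ell)$, it follows that
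$$\varpi\circ Z\circ(\phi_s\times\phi_{r-\ell})=\varpi\circ Z$$
on $\mathcal O$ near $(v,w)$. By (T2), formula (6) holds at $(\phi_sv,\phi_rv)$ with the same $\beta$.

Finally, $\pi Z=z(x,y)$, so $dZ$ sends $\mathcal H$ to vertical vectors. This proves (4). ∎

In particular, nonvertical vectors are dense in $\Omega$.

## 5. The space $N$ is isotropic

We use the following identity repeatedly. Let $I_1,I_2$ be smooth families in $\mathcal J_v$, both vanishing at a time $t$ that depends smoothly on the parameters. Then $(dI_2)(t)=-I_2'(t)\,dt$, so
$$\omega(I_1,dI_2)=\langle I_1'(t),I_2'(t)\rangle\,dt.\tag{7}$$

**Lemma 6.** *At every good point, $\beta$ and $\tilde\beta$ are scalars, and $0,1,\beta,\tilde\beta$ are distinct. For every $v\in\Omega$, the space $N_v$ is isotropic.*

*Proof.* Suppose $(v,\ell)$ is nondegenerate and $v$ is nonvertical. On $\mathcal H$, consider the quadratic forms $P=|\delta w|^2$ and $Q=|\delta v|^2$, and use the same letters for their polarizations. The form $P$ is positive definite. Define $\Theta$ by $Q=P(\Theta\,\cdot,\cdot)$. Where $\Theta\ne0$, put
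$$\psi=\operatorname{tr}(\Theta^2)/(\operatorname{tr}\Theta)^2.$$
Since $\Theta$ is $P$-self-adjoint, $\psi=1/d$ exactly when $\Theta$ is scalar. By (S), $\psi$ is locally the restriction of a smooth function on $\Sigma$.

*Step 1: the derivative of $\psi$ along $(0,X)$ vanishes.*

Take a good point. For $(s,r)$ near $(0,\ell)$, write each $\nu\in N_v$ as $K_\nu-J_\nu$, with $J_\nu\in L_s$ and $K_\nu\in L_r$. This identifies $\mathcal H$ with $N_v$. Put $G_\nu=J_\nu+\beta\nu\in L_\tau$ and $U(\nu,\mu)=\langle G_\nu'(\tau),G_\mu'(\tau)\rangle$.

We have $dJ_\mu=dK_\mu=dG_\mu$. By (7),
$$\omega(J_\nu,dJ_\mu)=Q(\nu,\mu)\,ds,\qquad \omega(\nu,dJ_\mu)=P(\nu,\mu)\,dr-Q(\nu,\mu)\,ds.$$
Applying (7) to $G_\nu,G_\mu$ and using $d\tau=c\,ds+a\,dr$, we obtain
$$Q((1-\beta)\nu,\mu)=c\,U(\nu,\mu),\qquad P(\beta\nu,\mu)=a\,U(\nu,\mu).\tag{8}$$
Thus $a\Theta(1-\beta)=c\beta$. Since $c\neq0$, the operator $1-\beta$ is invertible, and
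$$\Theta=(c/a)\,\beta(1-\beta)^{-1}.$$
As $\beta$ is constant, $\psi$ is independent of $(s,r)$. Good pairs are dense, so the derivative of $\psi$ along $(0,X)$ vanishes wherever $\psi$ is defined.

*Step 2: $\Theta$ is scalar.*

Fix a nonvertical $v$ and consider the pairs $(v,\phi_rv)$. In a parallel orthonormal frame, let $Y(r)$ be the normal Jacobi tensor with $Y(0)=0$ and $Y'(0)=1$. Then
$$Q(\nu,\nu)=|Y(r)^{-1}\nu(r)|^2,\qquad P(\nu,\nu)=|(Y(r)^*)^{-1}\nu(0)|^2.$$
The second formula follows by evaluating $\omega(Y\xi,K_\nu)$ at $0$ and at $r$. These formulas show that $\Theta\to1$ as $r\to0$.

Fix $0\ne\nu_0\in N_v$. Call $r$ exceptional if $Y(r)$ is singular or $\nu_0(r)=0$. The exceptional times form a closed discrete set. By Step 1, $\psi$ is constant on each complementary interval, and it equals $1/d$ on the two intervals adjacent to $0$.

Let $r_0\ne0$ be exceptional, and put $\varepsilon=r-r_0$. The map $Y'(r_0)$ sends $\ker Y(r_0)$ isomorphically onto $(\operatorname{im}Y(r_0))^\perp$. Hence $\varepsilon Y(r)^{-1}$ extends smoothly across $r_0$, and so do $\varepsilon^2P$ and $\varepsilon^2Q$. Also, $P$ is bounded below by a fixed positive definite form near $r_0$. Therefore $\det(\varepsilon^2P)$ vanishes to finite order, and $\varepsilon^m\Theta$ is smooth for some $m$.

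Since $\nu_0$ has at most a simple zero at $r_0$, there is $c_0>0$ with
$$\operatorname{tr}\Theta\ge Q(\nu_0,\nu_0)/P(\nu_0,\nu_0)\ge c_0\varepsilon^4.$$
Suppose $\Theta$ is scalar on one side of $r_0$. Then the trace-free part of $\varepsilon^m\Theta$ vanishes to infinite order at $r_0$. So $\psi\to1/d$ from the other side, and $\psi=1/d$ on that interval too. By induction, $\Theta$ is scalar at every nonexceptional time.

*Step 3: conclusion.*

At a good point, $\ell$ is nonexceptional because $w$ is nonvertical. So $\Theta$ is scalar, and hence so are $\beta$ and $\tilde\beta$.

For $\nu\ne0$, the fields $J_\nu$ and $K_\nu$ are nonzero and linearly independent. Thus $J_\nu+\lambda\nu\ne0$ for every real $\lambda$. For $\lambda=0,1,\beta,\tilde\beta$, this field vanishes at $0,\ell,\tau,\tilde\tau$ respectively. These times are pairwise nonconjugate, so the four scalars are distinct.

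The polynomial $\omega(J_\nu+\lambda\nu,J_\mu+\lambda\mu)$ has degree at most two in $\lambda$ and vanishes at $0,1,\beta$. Its quadratic coefficient $\omega(\nu,\mu)$ is therefore zero. By density and continuity, $N$ is isotropic throughout $\Omega$. ∎

## 6. The values of $N$ form a parallel bundle

Write $N_v(0)=\{\nu(0):\nu\in N_v\}$.

**Lemma 7.** *If $v\in\Omega$ is nonvertical, then $\nu'(0)\in N_v(0)$ for all $\nu\in N_v$.*

*Proof.* Call the pair $e(v,\ell)$ *admissible* if $(v,\ell)$ is nondegenerate and the map
$$\mathcal H\to N_v^*,\qquad (J,K)\mapsto\omega(\cdot,J)|_{N_v},$$
is an isomorphism. At an admissible pair, fix $0\ne\iota\in N_v^*$. For $(s,r)$ near $(0,\ell)$, let $(J,K)(s,r)\in\mathcal H(\phi_sv,\phi_rv)$ correspond to $\iota$. Define
$$P=|K'(r)|^2,\qquad Q=|J'(s)|^2,\qquad D=P\,\partial_s+Q\,\partial_r.$$

*Step 1: at every admissible pair,*
$$\omega(DJ,D^2J)=0.\tag{9}$$

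Regard $J$ as a field along $\gamma_v$ and $K$ as a field along $\gamma_w$. The left side of (9) is then built from $\iota$, the bundle $\mathcal H$, and derivatives along $(X,0)$ and $(0,X)$. It does not involve the orbit joining $v$ to $w$. By (S), it is continuous in $(v,w,\iota)$, and good pairs near an admissible pair are admissible. So it suffices to prove (9) at a good admissible pair.

Write $K=J+\nu$, where $\nu=\nu(s,r)\in N_v$, and put $J_\lambda=J+\lambda\nu$. Since $\iota$ is fixed, all parameter derivatives of $J$ are $\omega$-orthogonal to $N_v$. Since $N_v$ is isotropic, $\omega(J_\lambda,dJ_\lambda)$ is affine in $\lambda$. Using (7) at $\lambda=0$ and $\lambda=1$ gives
$$\omega(J_\lambda,dJ_\lambda)=(1-\lambda)Q\,ds+\lambda P\,dr.$$
This form annihilates the vector field
$$D_\lambda=\lambda P\,\partial_s-(1-\lambda)Q\,\partial_r.$$

For $\lambda=0,1,\beta,\tilde\beta$, the nonzero field $J_\lambda$ vanishes at the time $t=s,r,\tau,\tilde\tau$ respectively. By (7), $D_\lambda t=0$. So along each integral curve of $D_\lambda$, the field $J_\lambda$ stays in one Lagrangian subspace $L_t$. For these four values of $\lambda$,
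$$0=\omega(D_\lambda J_\lambda,D_\lambda^2J_\lambda)=\omega(D_\lambda J,D_\lambda^2J).$$
The second equality holds because derivatives of $\nu$ lie in $N_v$, and so pair trivially with each other and with derivatives of $J$.

The last expression is a polynomial in $\lambda$ of degree at most three. It has four distinct roots by Lemma 6, so it vanishes identically. Its cubic coefficient is $\omega(DJ,D^2J)$. This proves (9).

*Step 2: let the two endpoints merge.*

Let $v$ be nonvertical, and work in a parallel frame along $\gamma_v$. Write the Jacobi tensor that vanishes at $s$ with derivative $1$ as
$$Y(s,r)=(r-s)\widehat Y(s,r).$$
Here $\widehat Y$ is smooth and $\widehat Y(s,s)=1$. For $(s,r)$ near $(0,0)$, there is a unique $\mu=\mu_{s,r}\in N_v$ satisfying
$$\langle\nu(s),\widehat Y(s,r)^{-1}\mu(r)\rangle=\iota(\nu)\quad\text{for all }\nu\in N_v,$$
and it depends smoothly on $(s,r)$. Therefore the pairs with $s\ne r$ are admissible, and
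$$J=Y(s,\cdot)\,\widehat Y(s,r)^{-1}\mu(r),\qquad K=J-(r-s)\mu.$$

These formulas extend smoothly across $s=r$. On that diagonal $P=Q>0$, so $D$ is a positive multiple of $\partial_s+\partial_r$. Put $W_s=J(s,s)$, and let dots denote derivatives in $s$. By continuity, (9) gives
$$\omega(\dot W,\ddot W)=0.$$

Put $\xi(s)=\mu_{s,s}(s)$. The values and first derivatives at time $s$ of the Jacobi fields $W_s$, $\dot W_s$, $\ddot W_s$ are, respectively,
$$(0,\xi),\qquad(-\xi,\xi'),\qquad(-2\xi',\xi''-R\xi).$$
Both $\dot W$ and $\ddot W$ are $\omega$-orthogonal to $N_v$.

Now evaluate at $s=0$, and put $\nu=\mu_{0,0}$. By varying $\iota$, we can make $\nu$ any nonzero element of $N_v$. The field $\dot W+\nu$ has initial data $(0,\xi'+\nu')$ and is $\omega$-orthogonal to $N_v$. Hence $\xi'+\nu'\perp N_v(0)$. Differentiating the definition of $\xi$ gives $\xi'-\nu'\in N_v(0)$. Consequently
$$0=\omega(\dot W+\nu,\ddot W)=2\langle\xi'+\nu',\xi'\rangle=|\xi'+\nu'|^2.$$
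It follows that $2\nu'=\nu'-\xi'\in N_v(0)$. ∎

For $v\in\Omega$, define
$$F_v=\operatorname{span}\{\nu(0),\nu'(0):\nu\in N_v\},\qquad E_v=\mathbb Rv\oplus F_v.$$
Since $N_v$ is isotropic in $F_v\oplus F_v$, we have $\dim F_v\ge d$. By Lemma 7, equality holds on the dense set of nonvertical vectors. It then holds everywhere, by lower semicontinuity of rank. Thus $F$ and $E$ are smooth bundles over $\Omega$.

By Lemma 7 and the Jacobi equation, $F$ is parallel along geodesics and $R$-invariant on the nonvertical set. By continuity, both properties hold on all of $\Omega$. The Jacobi equation therefore splits along $F\oplus F^\perp$.

At a nondegenerate point this splitting gives $\mathcal H(v,w)\subset F_v\oplus F_w$. If $v$ and $w$ are also nonvertical, then
$$\mathcal H(v,w)\text{ is the graph of an isomorphism }F_v\to F_w.\tag{10}$$
By (S) and the density of nondegenerate points, (10) holds at all nearby pairs in $\mathcal O$ as well.

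## 7. Proof of Proposition 3

*Step 1: $E_{v'}=E_v$ for unit vectors $v'\in E_v$ near $v$.*

Work near a good pair $(v,w)$. Take a local section $\eta$ of $F$ near $w$, and regard it as a vertical vector field on $SM$. By (10) and (S), there is a smooth vector field $(\xi,\eta)$ near $(v,w)$ in $SM\times SM$ which is vertical in both factors and lies in $\mathcal H$ along $\mathcal O$. Its second component depends only on $w$. The value of $\xi$ at $(v,w)$ can be any vector in $F_v$.

Let $\zeta$ be a local section of $\mathbb RX\oplus N$ near $v$. By (1), $(\zeta,0)$ is tangent to $\mathcal O$. By (T4), so is the bracket $[(\xi,\eta),(\zeta,0)]$. Its second component is zero. By (1), its first component therefore lies in $\mathbb RX\oplus N_v$, and so projects under $d\pi$ into $E_v$.

That projection is the derivative of $d\pi(\zeta)$ in the direction $\xi$ along the fibre $S_xM$. The vectors $d\pi(\zeta)$ span $E$ near $v$. Hence the map $v\mapsto E_v$, from $S_xM\cap\Omega$ to the Grassmannian of $T_xM$, has zero derivative along $F_v$. By density, this holds throughout $\Omega$.

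Composing the flows of a local frame of $F$ on $S_xM$ now gives a $d$-dimensional submanifold through $v$ on which $E$ is constant. Since $v'\in E_{v'}$, this submanifold lies in the $d$-dimensional unit sphere of $E_v$. It is therefore open in that sphere.

*Step 2: $|\delta v|=|\delta w|$ on $\mathcal H$ at good pairs.*

For $(J,K)\in\mathcal H$, put $G=(1-\beta)J+\beta K\in L_\tau$ and $\delta u=G'(\tau)$. For $I\in L_0$ we have $\omega(I,G)=\beta\,\omega(I,K)$. By (3), this reads
$$\langle AI(\ell),\delta u\rangle=\beta\langle I(\ell),\delta w\rangle.$$
The vectors $I(\ell)$ fill $w^\perp$, and $Aw\perp\delta u$. Hence $A^*\delta u=\beta\,\delta w$. In the same way, $C^*\delta u=(1-\beta)\delta v$.

By (8), $\beta|\delta w|^2=a|\delta u|^2$ and $(1-\beta)|\delta v|^2=c|\delta u|^2$. Therefore
$$\frac{|A^*\delta u|^2}{a}+\frac{|C^*\delta u|^2}{c}=|\delta u|^2.\tag{11}$$

By (6), $\delta u$ is the derivative of $\operatorname{sgn}(c)\,Cv/|Cv|$ in the direction $\delta v$. So it is a nonzero multiple of $\kappa(v,\delta v)$, where
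$$\kappa(v,\xi)=|Cv|^2\,C\xi-\langle Cv,C\xi\rangle\,Cv.$$
Note that $\kappa(v,v)=0$. Let $\epsilon_1,\epsilon_2$ be the fixed signs of $a,c$. Using (3) and (10), we rewrite (11) as
$$\epsilon_1|A^{-1}Cv|\,|A^*\kappa|^2+\epsilon_2|v|\,|C^*\kappa|^2=|Cv|\,|\kappa|^2,\qquad \kappa=\kappa(v,\xi),\quad \xi\in E_v.\tag{12}$$
This holds on $e(\mathcal N)$, and hence on $\mathcal O$ near a given good pair $(v_0,w_0)$.

Fix $0\ne\xi_0\in F_{v_0}$. By Step 1, there is a smooth local section $\xi$ of $E$ that equals $\xi_0$ on the unit sphere of $E_{v_0}$ near $v_0$. Insert it in (12), and let $f$ be the difference of the two sides. The smooth function $f$ vanishes on $\mathcal O$ and depends on $w$ only through $y=\pi w$.

By (10), the derivative of $f$ along any vertical field on the first factor with values in $F$ has the same two properties. By iteration, $f(\cdot,w_0)$ vanishes to infinite order at $v_0$ on the unit sphere of $E_{v_0}$. On that sphere $A,C,\xi$ are fixed, so $f$ is real analytic near $v_0$ and vanishes there. By homogeneity, (12) holds with $\xi=\xi_0$ on an open cone in $E_{v_0}$.

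On this cone, (12) has the form
$$p_1\sqrt{q_1}+p_2\sqrt{q_2}=p_3\sqrt{q_3},$$
where the $p_i$ are nonzero polynomials on $E_{v_0}$, and
$$q_1=|A^{-1}Cv|^2,\qquad q_2=|v|^2,\qquad q_3=|Cv|^2.$$
Squaring twice shows that $4p_1^2p_2^2q_1q_2$ is the square of a polynomial. A positive definite quadratic form in $d+1\ge2$ variables is irreducible over $\mathbb R$. By unique factorization, $q_1$ and $q_2$ are proportional.

Thus $A^{-1}C$ is a multiple of an isometry on $E_{v_0}$. Differentiating (5) gives $|\delta w|=|\delta v|$.

*Step 3: conclusion.*

By (S) and the density of good pairs, $|\delta w|=|\delta v|$ at every nondegenerate point.

Let $v$ be nonvertical and $r\ne0$ small. By (10), $\mathcal H(v,\phi_rv)$ is the graph of an isometry $F_v\to F_{\phi_rv}$. For $(J,K)\in\mathcal H$ and $\nu\in N_v$, isotropy gives $\omega(\nu,J)=\omega(\nu,K)$, that is,
$$\langle\nu(0),\delta v\rangle=\langle\nu(r),\delta w\rangle.$$
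Taking the supremum over unit vectors $\delta v$ yields $|\nu(0)|=|\nu(r)|$. So $\langle\nu'(0),\nu(0)\rangle=0$ for all $\nu\in N_v$.

The bilinear form $\langle\nu'(0),\mu(0)\rangle$ on $N_v$ is symmetric by isotropy, so it vanishes. Lemma 7 now gives $\nu'(0)=0$. By density this holds at every $v\in\Omega$. Since $N$ is flow-invariant, its fields are parallel. ∎

## 8. Proof of Theorems A and B

Assume in addition that $M$ has finite volume. We now allow $d=0$, in which case $E_v=\mathbb Rv$. By Proposition 3, $d\le n-1$. We show that $d<n-1$ contradicts (F).

By Poincaré recurrence, $\Omega$ contains a forward recurrent vector $v_0$. Put $x=\pi v_0$. Choose a smooth map $h$ from a neighbourhood of $x$ to $\mathbb R^{d+1}$ such that $h(x)=0$ and $dh$ is an isomorphism on $E_{v_0}$.

By (1) and Proposition 3, the map $(v,w)\mapsto(v,h(\pi w))$ has injective differential on $T_{(v_0,v_0)}\Sigma$. It is therefore injective on $\Sigma$ near $(v_0,v_0)$. So there are a small Sasaki ball $\mathcal W\subset\Omega$ around $v_0$ and a constant $c_0>0$ with the following properties.

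- **(i)** If $v,w\in\mathcal W$ lie on one orbit and $h(\pi v)=h(\pi w)$, then $v=w$.
- **(ii)** For $w\in\mathcal W$ and $\zeta\in E_w$, we have $|dh(\zeta)|\ge c_0|\zeta|$.

Consider the open set
$$\mathcal A=\{tv:\ t>1,\ v\in S_xM\cap\mathcal W,\ \phi_tv\in\mathcal W\}\subset T_xM$$
and the map $\Phi=h\circ\exp_x:\mathcal A\to\mathbb R^{d+1}$.

If $\nu\in N_v$, then $s\mapsto s\nu(s)$ is also a Jacobi field, because $\nu$ is parallel. Hence the differential of $\exp_x$ at $tv$, restricted to $E_v$, is parallel transport onto $E_{\phi_tv}$. By (ii), $d\Phi|_{E_v}$ is invertible, with inverse of norm at most $1/c_0$. In particular, $\Phi$ is a submersion.

The same Jacobi fields give a bound independent of $t$. If $tv\in\mathcal A$ moves with velocity $\zeta\in E_v$, then $t$, $v$ and $\phi_tv$ each move with speed at most $2|\zeta|$.

By recurrence, choose $T>2$ with $\phi_Tv_0$ very close to $v_0$. Then $V_0=Tv_0$ lies in $\mathcal A$, and $\Phi(V_0)$ is as small as we wish. Solve the differential equation
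$$\dot V\in E_{V/|V|},\qquad d\Phi(\dot V)=-\Phi(V_0),\qquad V(0)=V_0.$$
The speed of the solution is at most $|\Phi(V_0)|/c_0$. By the preceding bound, the solution stays in a compact subset of $\mathcal A$ until time $1$, provided $\phi_Tv_0$ is close enough to $v_0$. Then $\Phi(V(1))=0$.

Thus $\Phi^{-1}(0)$ is a nonempty manifold of dimension $n-1-d$. By (i), each of its points $tv$ satisfies $\phi_tv=v$. In particular,
$$\Phi^{-1}(0)\subset\exp_x^{-1}(x).$$
The set on the right is discrete by (F). Hence $d=n-1$.

By Proposition 3, every geodesic with initial vector in $\Omega$ now has $n-1$ independent parallel normal Jacobi fields. So $R(\cdot,v)v=0$ for $v\in\Omega$. The sets $\Omega$, over all values of $d$, have dense union in $SM$. Therefore all sectional curvatures vanish.

This proves Theorem B. A secure manifold satisfies (G) trivially and (F) by Lemma 1, so it is flat if its volume is finite. Together with the security of closed flat manifolds [GS], this proves Theorem A. ∎
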